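\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\haus}{\mathcal H}
\newcommand{\dist}{\mathsf d}
\newcommand{\meas}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ncRCD}{ncRCD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

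\title{On the boundary of noncollapsed RCD spaces and of their subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the De Philippis--Gigli boundary and the Kapovitch--Mondino boundary of a noncollapsed $\RCD(K,N)$ space coincide, and that their complement is strongly convex. We also prove the Laplacian comparison for the distance from the boundary asked for by Bru\`e, Naber and Semola. It follows that if the closure of a regular domain in such a space is again noncollapsed RCD, then, away from the ambient boundary, both of its intrinsic boundaries equal its topological boundary and the domain is locally totally geodesic. No regularity of the domain is assumed beyond its being the interior of its closure.
\end{abstract}

\section{Introduction}

A noncollapsed $\RCD(K,N)$ space $(X,\dist,\haus^N)$, or $\ncRCD(K,N)$ space, has two intrinsic boundaries. The boundary $\partial X$ of De Philippis and Gigli \cite{DPG18} is the closure of the set of points having a half-space as a tangent cone. The boundary $\mathcal FX$ of Kapovitch and Mondino \cite{KM} is defined by induction on $N$: it consists of the points having a tangent cone $C(Z)$ with $\mathcal FZ\ne\varnothing$. Bru\`e, Naber and Semola \cite{BNS} proved $\mathcal FX\subseteq\partial X$ in general, and equality for Alexandrov spaces and for limits of manifolds with convex boundary. It has been conjectured that equality always holds, and in \cite[Remark 3.8]{DPG18} that $X\setminus\partial X$ is convex.

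Kapovitch and Zhu \cite{KZ} compared these notions with the topological boundary of a subspace. Let $\Omega\subseteq X$ be open and connected, and let $\dist_\Omega$ be its length metric, extended by continuity to $\bar\Omega$. Suppose that $\Omega={\rm Int}_{\rm top}(\bar\Omega)$ and that $\bar\Omega$ misses the boundary of $X$. For Alexandrov spaces they proved that the boundaries agree and that geodesics of $\bar\Omega$ between points of $\Omega$ are local geodesics of $X$. For $\ncRCD$ spaces they proved $\partial_{\rm top}\bar\Omega=\partial\bar\Omega$ when $\dist_\Omega$ is locally biLipschitz to $\dist$ \cite[Theorem 1.3]{KZ}. Their statement on geodesics in this case is conditional on the conjecture $\mathcal F=\partial$. We prove the whole statement unconditionally. Throughout, $N\ge2$ and geodesics are minimizing.

\begin{theorem}\label{thm:sub}
Let $X$ be an $\ncRCD(K,N)$ space and let $\Omega\subseteq X$ be open and connected, with $\Omega={\rm Int}_{\rm top}(\bar\Omega)$. If $(\bar\Omega,\dist_\Omega,\haus^N)$ is an $\ncRCD(K',N)$ space for some $K'$, then
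\begin{enumerate}
\item $\mathcal F\bar\Omega=\partial\bar\Omega=\partial_{\rm top}\bar\Omega\cup(\bar\Omega\cap\partial X)$;
\item every geodesic of $\bar\Omega$ with endpoints in $\Omega\setminus\partial X$ stays in $\Omega\setminus\partial X$ and is a local geodesic of $X$;
\item every geodesic of $\bar\Omega$ is a uniform limit of local geodesics of $X$.
\end{enumerate}
\end{theorem}

\begin{remark}
The examples in \cite[Remark 1.2]{KZ} show that $\Omega={\rm Int}_{\rm top}(\bar\Omega)$ cannot be dropped, and that the geodesics in (3) need not themselves be local geodesics of $X$. The second equality in (1) is the easy part of the theorem. It is close to a recent result of Li, Pasqualetto and Qian \cite{LPQ}, by which a measure preserving $1$-Lipschitz map between $\ncRCD(K,N)$ spaces is open on the interior.
\end{remark}

The remaining assertions rest on the following theorem about an arbitrary $\ncRCD$ space.

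\begin{theorem}\label{thm:main}
Let $X$ be an $\ncRCD(K,N)$ space with $\partial X\neq\varnothing$, and put $d=\dist(\cdot,\partial X)$.
\begin{enumerate}
\item $\Delta d\le-Kd$ on $X\setminus\partial X$ in the sense of distributions.
\item If $K\ge-(N-1)$, $x\in\partial X$ and $\haus^N(B_1(x))\ge v>0$, then
\[
\haus^{N-1}(\partial X\cap B_r(x))\ge c(N,v)\,r^{N-1}\qquad\text{for }0<r\le1,
\]
with $c(N,v)>0$.
\item Every tangent cone at a point of $\partial X$ has boundary. In particular $\mathcal FX=\partial X$.
\item If $\gamma:[0,1]\to X$ is a geodesic, then $\gamma((0,1))$ is either contained in $\partial X$ or disjoint from it. In particular $X\setminus\partial X$ is strongly convex.
\end{enumerate}
\end{theorem}

Item (1) answers \cite[Open Question 7.3]{BNS}, and (2) is conjectured in \cite{BNS}, where it is shown that (1) implies (2) and (3). The passage from (3) to convexity is due to \cite{KZ} and uses the work of Deng \cite{Deng}. The most recent progress we know of is by Pasqualetto, Peng and Violo \cite{PPV}, who give several equivalent forms of (1) and of (2) and leave their validity open. Our proof goes the other way round: we obtain (2) first, and (1) afterwards.

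There are two difficulties. The first is that the RCD condition gives the Bochner inequality for the Neumann problem, whereas (1) concerns the Dirichlet problem. On a manifold the boundary term of the former is the second fundamental form and that of the latter is its trace, as in Reilly's formula \cite{Reilly}. We take this trace at a positive distance $r$ from the boundary, using $N-1$ harmonic functions as a tangential frame. The errors are quadratic and are concentrated at distance about $r$, while the Neumann inequality gives a favourable term spread over many scales. So the errors can be absorbed for suitable $r$. The second difficulty is that small pieces of boundary might accumulate at a point and disappear in its tangent cones. We exclude this by examining such a point of almost maximal density.

Several tools are adapted from elsewhere. Lemma \ref{lem:coord} is a boundary version of the transformation theorem of \cite{CJN,BNS}. The covering in Proposition \ref{prop:reilly} uses cone splitting as in \cite{CN}. Growth rates of harmonic functions on tangent cones were used to remove singular sets in \cite{Sz,HS}.

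Section \ref{sec:prelim} collects known facts. Section \ref{sec:flat} proves the Dirichlet Bochner inequality near almost flat boundary points. Theorems \ref{thm:main} and \ref{thm:sub} are proved in Sections \ref{sec:intrinsic} and \ref{sec:extrinsic}, and Section \ref{sec:app} gives applications.

\section{Preliminaries}\label{sec:prelim}

We write $\meas=\haus^N$, $\sigma=\haus^{N-1}|_{\partial X}$ and $\HH=\R^{N-1}\times[0,\infty)$. Integrals are taken with respect to $\meas$. After scaling we may assume $K\ge-(N-1)$. Constants $c,C>0$ depend only on $N$ unless stated otherwise.

\subsection{Structure theory}

Let $\mathcal V(x,r)$ be $\meas(B_r(x))$ divided by the volume of a hyperbolic $r$-ball. It is continuous in $x$ and nonincreasing in $r$. Its limit $\Theta(x)$ as $r\to0$ is lower semicontinuous. We call $x$ \emph{$(\tau,r_0)$-pinched}, where $r_0\le1$, if $\Theta(x)-\mathcal V(x,r_0)<\tau$.

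Suppose that the points $x_i$ stay in a bounded set and are $(\tau_i,s_i)$-pinched, with $\tau_i\to0$ and $r_i\le\tau_is_i$. By \cite{DPG16,DPG18}, every limit of $(X,\dist/r_i,x_i)$ is a metric cone $Y=C(Z)$ with vertex at the base point, where the density is $\lim\Theta(x_i)$. The space $Z$ is $\ncRCD(N-2,N-1)$ of diameter at most $\pi$ \cite[Lemma 4.1]{KM}. It is an interval or a circle if $N=2$. The cone has boundary exactly when $Z$ does, and then $\partial Y=C(\partial Z)$. By the splitting theorem, the vertices of $Y$ form the Euclidean factor of a splitting $Y=\R^k\times C(Z')$.

The next statement collects \cite[Theorems 1.2, 1.4, 1.8, Remark 1.3 and Section 8]{BNS}.

\begin{theorem}\label{thm:BNS}
Let $X$ be $\ncRCD(-(N-1),N)$.
\begin{enumerate}
\item If $x\in\partial X$, $\meas(B_1(x))\ge v$ and $s\le r\le1$, then $\sigma(B_r(x))\le C(N,v)r^{N-1}$ and $\meas(\{d<s\}\cap B_r(x))\le C(N,v)sr^{N-1}$.
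\item The measures $\sigma$ converge weakly under noncollapsed pointed Gromov--Hausdorff (pGH) convergence.
\item For each $\delta'>0$ there is $\delta(N,\delta')>0$ such that the following holds if $x_0\in\partial X$ and $\Theta(x_0)>\frac12-\delta$. For all $x\in\partial X$ near $x_0$ and all uniformly small $r$, the space $(X,\dist/r,x)$ is $\delta'$-close to $(\HH,0)$ in the pGH sense, and $\sigma(B_r(x))\ge cr^{N-1}$.
\item There is a closed set $C_X$ of singular points, of Hausdorff dimension at most $N-2$, such that $X\setminus C_X$ is a topological $N$-manifold with boundary $\partial X\setminus C_X$.
\end{enumerate}
\end{theorem}

Points with $\Theta=\frac12$ are dense in $\partial X$, so $\supp\sigma=\partial X$. Moreover $\mathcal FX\subseteq\partial X$, and one of these sets is empty only if the other is \cite[Section 2.2]{KZ}. We also use \cite[Theorems 1.1, 1.3 and 6.5]{Deng}, in the following form.

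\begin{theorem}\label{thm:Deng}
Geodesics in an $\ncRCD(K,N)$ space do not branch, and $\meas\times\meas$-a.e.\ pair of points is joined by a geodesic consisting of regular points. If $\gamma$ is a geodesic and $s,t$ lie in a compact interval of interior parameters, then for small $r$ the pGH distance between $B_r(\gamma(s))$ and $B_r(\gamma(t))$ is at most $Lr|s-t|^{\alpha_0}$. Here $L,\alpha_0>0$ and the admissible range of $r$ do not depend on $s,t$.
\end{theorem}

In particular $X\setminus\partial X$ is connected.

\subsection{Calculus}

Let $O\subseteq X$ be open, and let $v\in W^{1,2}_\loc(O)$ have locally bounded Laplacian in $O$. If $O$ meets $\partial X$, this includes the Neumann condition, since test functions need not vanish on $\partial X$. Then $v$ is locally Lipschitz, and for $r\le1$ and $B_{2r}\Subset O$,
\[
\sup_{B_r}|\nabla v|\le Cr^{-1}\sup_{B_{2r}}|v|+Cr\sup_{B_{2r}}|\Delta v|,
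\]
see \cite{Jiang}. The following facts are obtained from \cite{Gigli,Han} by multiplying with test cutoff functions. The tangent module has dimension $N$, $\hess v\in L^2_\loc$ and $\operatorname{tr}\hess v=\Delta v$. For two such functions,
\[
\nabla(\nabla v\cdot\nabla v')=\hess v(\nabla v')+\hess v'(\nabla v).
\]
If also $\Delta v\in W^{1,2}_\loc(O)$, then
\begin{equation}\label{eq:boch}
\int\varphi\,\bigl(|\hess v|^2+K|\nabla v|^2+\nabla v\cdot\nabla\Delta v\bigr)\le-\int\hess v(\nabla v,\nabla\varphi)
\end{equation}
for all $0\le\varphi\in W^{1,2}\cap L^\infty$ with compact support in $O$.

Given finitely many functions, the difference of the two sides of \eqref{eq:boch}, applied to their linear combinations, is a positive semidefinite matrix of measures. So \eqref{eq:boch} may also be tested with a Lipschitz field of positive semidefinite matrices.

\subsection{The Dirichlet problem}

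\begin{definition}
Let $\G\subseteq X$ be the open set of points $x$ for which there is $c_x>0$ such that $\sigma(B_r(y))\ge c_xr^{N-1}$ for all $y\in\partial X\cap B_{c_x}(x)$ and $r\le c_x$.

A \emph{Dirichlet solution} on an open set $O$ is a continuous $h\in W^{1,2}_\loc(O)$ that vanishes on $O\cap\partial X$, is positive elsewhere, and satisfies
\[
\Delta h=F:=\lambda h-q\qquad\text{in }O\setminus\partial X.
\]
Here $\lambda\in\R$, and $q\ge0$ is Lipschitz and vanishes on $\partial X$. For such $h$, the term $\Delta h$ in \eqref{eq:boch} means $F$.
\end{definition}

On compact subsets of $\G$, the two-sided bound on $\sigma$ bounds the $(N-1)$-dimensional content of $\partial X\cap B_r(y)$ from below. It therefore bounds the relative capacity of this set from below \cite[Theorem 5.9]{HK}. By \cite[Theorem 5.1]{BMS}, bounded harmonic functions with zero Sobolev boundary values on $\partial X$ then decay like a positive power of $d$. The same holds for a bounded right-hand side, which changes the solution on $B_r$ by $O(r^2)$. The constants depend only on $N$, the volume bound and the lower bound for $\sigma$.

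\begin{lemma}\label{lem:conv}
Let $(X_i,x_i)\to(Y,y)$ be a noncollapsed sequence. Suppose that $\sigma_i(B_r(x))\ge c_0r^{N-1}$ for $x\in\partial X_i\cap B_R(x_i)$ and $r\le1$. Then $\partial X_i\to\partial Y$ in $B_R(y)$, in the Kuratowski sense.

Let $h_i$ be uniformly bounded Dirichlet solutions on $B_R(x_i)$ with $\sup|F_i|\to0$. Then a subsequence converges, locally uniformly and strongly in $W^{1,2}_\loc$, to a function that vanishes on $\partial Y$ and is harmonic off $\partial Y$.
\end{lemma}

\begin{proof}
The first claim follows from Theorem \ref{thm:BNS}(2) and $\supp\sigma=\partial Y$. The $h_i$ are equicontinuous by the preceding paragraph. Away from the boundary they converge strongly to a harmonic function \cite[Theorem 4.4]{AH}. Let $\chi$ be a cutoff function. Testing the equation with $\chi^2h_i$, and then with $\chi^2\min(h_i,s)$, gives $\int_{\{h_i<s\}}\chi^2|\nabla h_i|^2=O(s)$ uniformly in $i$. So no energy concentrates at the boundary.
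\end{proof}

\section{The Bochner inequality at almost flat boundary points}\label{sec:flat}

\begin{proposition}\label{prop:flat}
There is $\delta=\delta(N)\in(0,\frac14)$ with the following property. Let $h$ be a Dirichlet solution on $O$, and let $x_0\in O\cap\partial X$ satisfy $\Theta(x_0)>\frac12-\delta$. Then, in a neighborhood of $x_0$, we have $\hess h\in L^2$ and $|\nabla h|\in W^{1,2}$, and \eqref{eq:boch} holds for $v=h$ and all compactly supported Lipschitz $\varphi\ge0$. These $\varphi$ need not vanish on $\partial X$.
\end{proposition}

The proof fills this section. We shall complete $h$ to a map $U=(u_1,\dots,u_{N-1},h)$ with $u_a$ harmonic near $x_0$, and we write
\[
G_{ij}=\nabla U_i\cdot\nabla U_j,\qquad g_a=G_{aN},\qquad f=G_{NN},\qquad H_a=\hess u_a,\qquad S=\hess h.
\]
The indices $a,b$ run from $1$ to $N-1$, and repeated indices are summed. Block diagonal refers to the splitting $\R^{N-1}\oplus\R$.

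A small parameter $\eps=\eps(N)$ is fixed at the end of the proof, and the constants $c,C$ do not depend on it. Constants $C_*$ may depend on $X$, $U$, $\eps$ and the cutoff $\chi$ introduced below, but never on a scale parameter.

\subsection{Coordinates}

\begin{lemma}\label{lem:coord}
Given $\eps>0$, if $\delta$ is small enough there are harmonic functions $u_a$ near $x_0$ and $r_0>0$ with the following property. For $x\in\partial X\cap B_{r_0}(x_0)$ and $r\le r_0$ there are an invertible block diagonal matrix $T$ with $T_{NN}>0$, and a pointed $\eps$-GH approximation $\iota:(B_{100r}(x),\dist/r)\to\HH\cap B_{100}(0)$, such that
\begin{gather*}
|r^{-1}T(U-U(x))-\iota|+|\iota_N-d/r|+rT_{NN}|F|\le\eps\quad\text{on }B_{100r}(x),\\
\fint_{B_{100r}(x)}|TGT^t-I|\le\eps .
\end{gather*}
\end{lemma}

\begin{proof}
Choose $\tau\ll\eps$, then $\delta'\ll\tau$, then $\delta$ from Theorem \ref{thm:BNS}(3). In the compactness arguments below $\tau$ is fixed and $\delta'\to0$, and Lemma \ref{lem:conv} applies. In particular $\iota_N$ is as close to $d/r$ as we wish.

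\textbf{Step 1:} $m(r):=\sup_{B_r(x_0)}h\ge r^{3/2}/C_*$ for small $r$.

Let $s=d(z)$ be small and $k=2N+2$. By Laplacian comparison, $v=e^{-k\dist(z,\cdot)^2/s^2}-e^{-k}$ satisfies $\Delta v\ge|\lambda|v$ on $B_s(z)\setminus\bar B_{s/2}(z)$. Since $\Delta h\le|\lambda|h$, the maximum principle gives
\[
h\ge c\,\bigl(1-\dist(z,\cdot)/s\bigr)\inf_{B_{s/2}(z)}h\qquad\text{on }B_s(z).
\]
Fix a small $\theta_0$ with $c\theta_0/4\ge\theta_0^{3/2}$. Let $z_j$ correspond to $e_N\in\HH$ at the scale $\theta_0^j$ around $x_0$. For large $j$, the ball $B_{d(z_{j+1})/2}(z_{j+1})$ lies in $B_{(1-\theta_0/4)d(z_j)}(z_j)$. So the infimum of $h$ on these balls drops by at most a factor $\theta_0^{3/2}$ at each step. It is positive to begin with, which proves the claim.

\textbf{Step 2:} a first good scale.

Call $T$ \emph{good at $(x,r)$} if, on $B_r(x)$, we have $rT_{NN}|F|\le\delta'$ and $r^{-1}T(U-U(x))$ is within $\tau$ of a pointed $\delta'$-GH approximation to the unit half-ball.

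By Step 1 there are arbitrarily small $r$ with $m(2r)\le4m(r)$. At such a scale, the rescaled Laplacian of $h/m(2r)$ is at most $C_*r^{1/2}$ in absolute value. So $h/m(2r)$ is close to a harmonic function $0\le h_\infty\le1$ on the half-ball of radius $2$, which vanishes on $\partial\HH$ and has supremum at least $\frac14$ on the unit half-ball. Reflection and the Hopf lemma give $\partial_Nh_\infty(0)\ge c$. Hence $h_\infty$ is almost linear at a smaller scale depending only on $N$ and $\tau$.

Take for $u_a$ harmonic approximations, at scale $r$, of the first $N-1$ coordinates of $\HH$ \cite{AH,BNS}. We obtain a good matrix at $(x_0,r_1)$ for some $r_1$, which can be taken as small as we like.

\textbf{Step 3:} iteration.

Let $T$ be good at $(x,r)$. In the limit $\delta'\to0$, the normalized map becomes a map $U_\infty$ of the unit half-ball with $|U_\infty-{\rm id}|\le\tau$. Its first $N-1$ components have harmonic even extensions, and its last component has a harmonic odd extension. Thus
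\[
|DU_\infty-I|+|D^2U_\infty|\le C\tau\quad\text{on }B_{3/4},
\]
and $DU_\infty$ is block diagonal on $\partial\HH$.

Fix $\theta=\theta(N)$ with $C\theta\ll1$. By Taylor's formula, for each $x'\in\partial X\cap B_{r/2}(x)$ there is a good matrix $T'$ at $(x',\theta r)$ with $|T'T^{-1}-I|\le C\tau$. The condition on $F$ persists because $\theta T'_{NN}\le T_{NN}$. Strong convergence also gives $\fint_{B_{r/2}(x)}|TGT^t-I|\le C\tau$.

Iterating, we get good matrices at $(x,\theta^kr_1)$ for all $x\in\partial X\cap B_{r_1/2}(x_0)$ and $k\ge1$. Given $r$, use the one with $\theta/200<r/(\theta^kr_1)\le1/200$. This costs a factor depending only on $N$.
\end{proof}

We work in a ball $V$ centered at $x_0$, which we shrink when needed. For $r>0$ and $d(y)\le r$, let
\[
A_r(y)=P_r(y)\oplus w_r(y)
\]
be the average of the block diagonal part of $G$ with the weight $(1-\dist(y,\cdot)/r)_+$. For $y\notin\partial X$ put $A(y)=P(y)\oplus w(y)=A_{d(y)}(y)$. We write $P^{ab}$ for the entries of $P^{-1}$, and $|M|_A=|A^{-1/2}MA^{-1/2}|$.

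Apply Lemma \ref{lem:coord}, with $\eps/C$ in place of $\eps$, at a boundary point nearest to $y$. Then $TA_r(y)T^t$ is close to $I$, and differentiating the average gives
\begin{equation}\label{eq:dA}
\bigl(|\nabla A_r|_{A_r}+|\partial_rA_r|_{A_r}\bigr)(y)\le\frac Cr\fint_{B_{2r}(y)}|G-A_r(y)|_{A_r(y)}\le\frac\eps r .
\end{equation}
So $|\nabla A|_A\le\eps/d$. If $s$ and $\dist(y,z)$ are at most a dimensional multiple of $r$, integration gives
\begin{equation}\label{eq:slow}
C^{-1}(s/r)^\eps A_r(y)\le A_s(z)\le C(r/s)^\eps A_r(y).
\end{equation}
In particular the eigenvalues of $A$ lie between $d^\eps/C_*$ and $C_*d^{-\eps}$.

Put $\rho=h/\sqrt w$, extended by $0$ on $\partial X$. Lemma \ref{lem:coord} and the gradient estimate give
\begin{equation}\label{eq:rho}
\frac d2\le\rho\le2d,\qquad|G|_A\le C,\qquad P_r^{ab}G_{ab}\le C,\qquad\Bigl|\nabla\rho-\frac{\nabla h}{\sqrt w}\Bigr|\le Cd\,|\nabla A|_A .
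\end{equation}
Hence $|F|\le C_*d^{1-\eps}$ and $|\nabla F|\le C_*d^{-\eps}$. After shrinking $V$,
\begin{equation}\label{eq:low}
(1+|K|)w+F^2+|\nabla F|^2\le d^{-1/2}\le w/d^2,\qquad d|F|\le\eps\sqrt w .
\end{equation}

\subsection{Weighted Hessian estimates}

On $V\setminus\partial X$ define
\[
\Gamma=|G-A|_A,\qquad e_u=wP^{ab}\langle H_a,H_b\rangle,\qquad e=|S|^2+e_u+d^{-1/2}.
\]
By a \emph{Whitney ball} we mean a ball $B_{d(y)/8}(y)$. The product rule, and \eqref{eq:boch} with an interior cutoff, give
\begin{equation}\label{eq:crude}
w|\nabla G|_A^2\le Ce,\qquad\fint_Be\le Cw(y)/d(y)^2\quad\text{for }B=B_{d(y)/8}(y).
\end{equation}

We need a weighted Poincar\'e inequality of the type introduced in \cite{BS}. For $x\in\partial X$ and $v\in W^{1,2}_\loc(V\setminus\partial X)$,
\begin{equation}\label{eq:poinc}
\inf_{k\in\R}\fint_{B_r(x)}|v-k|\le C\fint_{B_{Cr}(x)}d\,|\nabla v| .
\end{equation}
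To prove it, let $z\in B_r(x)\setminus\partial X$. Take the points corresponding to $e_N$ at the scales $2^jd(z)\le Cr$ around a boundary point nearest to $z$. By flatness they yield a chain of Whitney balls from the one centered at $z$ to a fixed one of size comparable to $r$. Consecutive balls overlap in a definite proportion, there are at most $C$ balls of each dyadic size, and $\dist(z,z')\le Cd(z')$ along the chain. The means of $v$ on the first and last balls therefore differ by at most
\[
C\int_{\{z'\in B_{Cr}(x):\ \dist(z,z')\le Cd(z')\}}d(z')^{1-N}|\nabla v|(z').
\]
Integrating in $z$ proves \eqref{eq:poinc}.

Fix a large $\Lambda=\Lambda(N)$ and put
\[
\bar e_r(y)=\fint_{B_{\Lambda r}(y)}(d/r)^{3/2}e,\qquad\bar e(y)=\bar e_{d(y)}(y).
\]
By \eqref{eq:slow}, \eqref{eq:crude} and Theorem \ref{thm:BNS}(1), $\bar e_r\le Cw_r/r^2$. The next lemma is where the Neumann and Dirichlet conditions interact. It bounds the off-diagonal entries $g_a$ themselves, and not only their oscillation.

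\begin{lemma}\label{lem:osc}
If $d(y)\le r$, then
\[
\fint_{B_{4r}(y)}|G-A_r(y)|_{A_r(y)}\le Cr\bigl(\bar e_r(y)/w_r(y)\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $x$ be a boundary point nearest to $y$. Rescale so that $r=1$, and normalize $U$ as in Lemma \ref{lem:coord}. Let $B=B_5(x)$ and $\bar G=\fint_BG$, which is close to $I$. By \eqref{eq:poinc}, \eqref{eq:slow}, \eqref{eq:crude} and the Cauchy--Schwarz inequality, $\fint_B|G-\bar G|$ satisfies the required bound; here we take $\eps\le1/8$. So does $\sup_B|F|$, because of the term $d^{-1/2}$ in $e$. It remains to show that
\begin{equation}\label{eq:mean}
|\bar G_{aN}|\le C\fint_B|G-\bar G|+C\sup_B|F| .
\end{equation}

Let $Y$ be a smooth vector field on $\HH$, supported in $B_3(0)$, with $Y_N=0$ on $\partial\HH$. Test the equation of $U_i$ with $Y_i(U)$ and sum over $i$:
\begin{equation}\label{eq:div}
\int_BG_{ij}\,\partial_jY_i(U)=-\int_BF\,Y_N(U).
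\end{equation}
Denote points of $\HH$ by $(\xi',\xi_N)$. Fix a bump function $\phi(\xi')\ge0$ supported in the unit ball, and a nonincreasing $\psi(\xi_N)$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix $\psi_1\in C_c^\infty(0,2)$ with $\int_0^\infty\psi_1=\int_0^\infty\psi$. The fields
\[
Z^b=\phi\,\psi_1\,e_b+\partial_b\phi\,\Bigl(\int_0^{\xi_N}(\psi-\psi_1)\Bigr)e_N
\]
vanish on $\partial\HH$ and satisfy $\dive Z^b=\psi\,\partial_b\phi$. So $Y=\phi\psi\,e_a-\bar G_{ab}\bar G^{-1}Z^b$ may be used in \eqref{eq:div}, and
\[
\bar G_{ij}\partial_jY_i=\bar G_{aN}\,\phi\,\psi'.
\]
The function $\phi\psi'$ has a sign. Also $\int_B|\phi\psi'|(U)\ge c$, since $U$ is close to a GH approximation. This proves \eqref{eq:mean}.
\end{proof}

Fix a Lipschitz function $\chi$ supported in a ball concentric with $V$ and smaller by a large dimensional factor. Let $\zeta>0$ be a bounded smooth function on $(0,\infty)$ with $|t\zeta'(t)|\le\frac54\zeta(t)$. Inside integrals, $\zeta$ and its derivatives are evaluated at $\rho$. Put
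\[
I_\zeta(v)=\int\chi^2\zeta\,v,\qquad R_\zeta=C_*\int_V\zeta\,d^{-1/2},
\]
where $C_*$ may increase from line to line and does not depend on $\zeta$.

We have $\chi^2(y)\le2\chi^2(z)+C_*\dist(y,z)^2$. By \eqref{eq:crude} and the bound on $\bar e$, local estimates involving $e$ or $\bar e$ can therefore be summed with the weight $\chi^2\zeta$ at the cost of $R_\zeta$. Since $\frac32>\frac54$, Fubini's theorem gives $I_\zeta(\bar e)\le CI_\zeta(e)+R_\zeta$.

By \eqref{eq:dA} and Lemma \ref{lem:osc}, $w|\nabla A|_A^2\le C\bar e$. On a Whitney ball $B$, Lemma \ref{lem:osc} bounds the difference between $A$ and $\fint_BG$, and the Poincar\'e inequality bounds the oscillation of $G$. Thus $\int_Bw\Gamma^2/d^2\le C\int_{2B}(e+\bar e)$. Altogether,
\begin{equation}\label{eq:hardy}
I_\zeta\bigl(w\Gamma^2/d^2+w|\nabla A|_A^2\bigr)\le CI_\zeta(e)+R_\zeta .
\end{equation}

We do not yet know that $S$ is square integrable up to the boundary. The next lemma controls it by the $H_a$, which are.

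\begin{lemma}\label{lem:hess}
There is $\alpha=\alpha(N)\in(0,\frac14]$ such that, if $\eps\le\alpha/10$ and $\zeta_r(t)=(rt)^\alpha(r+t)^{-2\alpha}$, then
\[
I_{\zeta_r}(e)\le CI_{\zeta_r}(e_u)+R_{\zeta_r}<\infty\qquad\text{for all }r>0.
\]
\end{lemma}

\begin{proof}
The right side is finite because $e_u\le C_*d^{-2\eps}\sum_a|H_a|^2$. For $s>0$ let $\zeta(t)=\frac t{t+s}\zeta_r(t)$. The function $t\zeta'/\zeta$ is decreasing, with values in $[-\alpha,1+\alpha]$. Hence
\[
-C\zeta\le t^2\zeta''\le2\alpha\zeta .
\]
Since $\zeta=O(t^{1+\alpha})$ at $0$, \eqref{eq:crude} and Theorem \ref{thm:BNS}(1) give $I_\zeta(e+w/d^2)<\infty$. We drop the subscript $\zeta$ and put
\[
|g|^2=P^{ab}g_ag_b,\qquad e_g=P^{ab}\nabla g_a\cdot\nabla g_b\le Ce,\qquad L=I(|g|^2/d^2).
\]
As $|g|^2\le w\Gamma^2$, \eqref{eq:hardy} gives $L\le CI(e)+R$.

\textbf{Step 1:} $I(e_g)\le C\alpha L+C\alpha^{-1}(I(e_u)+R)$.

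For a test function $\varphi$ supported off $\partial X$, integrate the identity
\[
\nabla u_a\cdot\nabla(\nabla h\cdot\nabla\varphi)-\nabla h\cdot\nabla(\nabla u_a\cdot\nabla\varphi)=S(\nabla u_a,\nabla\varphi)-H_a(\nabla h,\nabla\varphi).
\]
Since $\nabla g_a=S(\nabla u_a)+H_a(\nabla h)$, we get
\[
\int\nabla g_a\cdot\nabla\varphi=\int\bigl(2H_a(\nabla h)+F\nabla u_a\bigr)\cdot\nabla\varphi .
\]
By density this holds for $\varphi\in W^{1,2}$ with compact support off $\partial X$.

Take $\varphi=\chi^2\zeta P^{ab}g_b$ and sum over $a$. This choice, and the integration by parts below, are justified by cutting off where $\rho$ is comparable to a small $s'$. The additional terms are at most $C\int_{\{\rho\le2s'\}}\chi^2\zeta(e+w/d^2)$, apart from terms containing $\nabla\chi$ that are smaller still, and they tend to $0$.

On the left, the term containing $\zeta'$ is $\frac12\int\chi^2\zeta'P^{ab}\nabla(g_ag_b)\cdot\nabla\rho$. Replace $\nabla\rho$ by $\nabla h/\sqrt w$, and integrate by parts using $\Delta h=F$. The main term becomes $-\frac12\int\chi^2\zeta''|g|^2f/w$. Every other term on the left, except $I(e_g)$, contains $\nabla\chi$, or $|\nabla A|_A\le\eps/d$, or $|F|/\sqrt w\le\eps/d$. On the right, the normalized size of $2H_a(\nabla h)+F\nabla u_a$ is at most $C(\sqrt{e_u}+|F|)$. Using \eqref{eq:low} and Cauchy--Schwarz,
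\begin{align*}
I(e_g)\le{}&\frac12\int\chi^2\zeta''\frac fw|g|^2+C\bigl(I(e_u)+R\bigr)\\
&+C\bigl(\sqrt{I(e_g)}+\sqrt L\bigr)\bigl(\eps\sqrt L+\sqrt{I(e_u)+R}\bigr).
\end{align*}
The first term is at most $C\alpha L$. Young's inequality finishes the step.

\textbf{Step 2:} $I(e)\le CI(e_g+e_u)+R$.

Let $B$ be a Whitney ball, and normalize $U$ so that $A=I$ at its center. Let $G'=(G_{ab})$ and $\bar G'=\fint_{2B}G'$. Then $|\bar G'-I|\le\frac14$. Put $\phi=\min(1,2|G'-\bar G'|)$.

Where $\phi<1$ we have $G'\ge I/4$. There the formula $S(\nabla u_a)=\nabla g_a-H_a(\nabla h)$ controls $S$ on a hyperplane, and $\operatorname{tr}S=F$ controls the remaining entry. So $|S|^2\le C(e_g+e_u+F^2)$ on this set.

For the set $\{\phi=1\}$, apply \eqref{eq:boch} to $h$, with test function $\phi^2$ times the square of a cutoff for $B$ in $2B$. Together with the Poincar\'e inequality for $G'$ this gives, in the original normalization,
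\[
\int_B\phi^2|S|^2\le C\int_{2B}(e_u+d^{-1/2}).
\]
Summing over a Whitney cover of bounded overlap proves the step.

The two steps give $I(e)\le C\alpha I(e)+C\alpha^{-1}(I(e_u)+R)$, with $C$ independent of $\alpha$. Fix $\alpha$ so that the first term, which is finite, can be absorbed. Then let $s\to0$.
\end{proof}

\subsection{The flux through the boundary}

Let $\psi$ be as in Lemma \ref{lem:osc} and put $\eta=\psi(\rho/r)$. This function equals $1$ near $\partial X$. Define
\[
J(r)=\int\chi^2S(\nabla h,\nabla\eta).
\]

\begin{lemma}\label{lem:flux}
If $\eps=\eps(N)$ is small enough, then $\liminf_{r\to0}J(r)\le0$.
\end{lemma}

\begin{proof}
Put
\[
\beta(r)=I_{\zeta_r}(e_u),\qquad\kappa(r)=\int_{\{\rho<r\}}\chi^2(\rho/r)^{2\eps}e_u .
\]
By dominated convergence, $R_{\zeta_r}\to0$ as $r\to0$. We write $\mathcal E$ for any quantity whose absolute value is at most $C\beta(r)+o(1)$. Let $D=\{r\le\rho\le2r\}$. On $D$ we have $\zeta_r\ge c$, so Lemma \ref{lem:hess} and \eqref{eq:hardy} give
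\begin{equation}\label{eq:layer}
\int_D\chi^2\bigl(e+w\Gamma^2/r^2+w|\nabla A|_A^2\bigr)=\mathcal E .
\end{equation}

\textbf{Step 1:} the Neumann inequality.

Let $s(y)=\max(d(y),r/2)$ and $W=w_sP_s^{-1}$. This matrix field is Lipschitz up to the boundary, and it equals $wP^{-1}$ on $D$. Put
\[
Q=\int\chi^2\eta\,W^{ab}\langle H_a,H_b\rangle .
\]
By \eqref{eq:slow}, $Q\ge c\kappa(r)$. Testing \eqref{eq:boch} for the $u_a$ with $\chi^2\eta W$ gives
\[
Q\le-\int H_a\bigl(\nabla u_b,\nabla(\chi^2\eta W^{ab})\bigr)+o(1).
\]
By \eqref{eq:dA}, \eqref{eq:rho} and Lemma \ref{lem:osc}, the terms with $\nabla\chi$ and $\nabla W$ total at most
\[
\frac Q2+C\int\chi^2\eta\,\bar e_s+C_*\int_V\eta\,w_s .
\]
The last integral is $o(1)$. By Fubini's theorem, the middle one is at most
\[
C\int_{\{d\le Cr\}}\chi^2(d/r)^{3/2}e+o(1)\le CI_{\zeta_r}(e)+o(1).
\]
Hence
\begin{equation}\label{eq:neu}
c\kappa(r)\le-\int\chi^2W^{ab}H_a(\nabla u_b,\nabla\eta)+\mathcal E .
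\end{equation}

\textbf{Step 2:} taking the trace.

Let $\vartheta=\psi'(\rho/r)/(r\sqrt w)$, which is supported in $D$. By \eqref{eq:rho}, $|\nabla\eta-\vartheta\nabla h|\le C|\nabla A|_A$ on $D$. Add $J(r)$ to \eqref{eq:neu} and use \eqref{eq:layer}:
\[
J(r)+c\kappa(r)\le\int\chi^2\vartheta\,\bigl[S(\nabla h,\nabla h)-W^{ab}H_a(\nabla u_b,\nabla h)\bigr]+\mathcal E .
\]
Let $v_i=(A^{-1/2})_{ij}\nabla U_j$. Since the tangent module has dimension $N$, the tensor $\sum_iv_i\otimes v_i$ has the same eigenvalues as the Gram matrix $A^{-1/2}GA^{-1/2}$. Therefore $|\sum_iS(v_i,v_i)-F|\le C\Gamma|S|$. On $D$ this reads
\[
S(\nabla h,\nabla h)=-W^{ab}S(\nabla u_a,\nabla u_b)+O\bigl(w|F|+w\Gamma|S|\bigr).
\]
So the bracket above equals $-W^{ab}\nabla g_a\cdot\nabla u_b$, up to this error. As $|\vartheta|w\le C\sqrt w/r$, the error contributes $\mathcal E$, by \eqref{eq:layer} and $|F|\le C_*d^{1-\eps}$.

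Since $u_b$ is harmonic, the remaining term is
\[
-\int\chi^2\vartheta W^{ab}\nabla g_a\cdot\nabla u_b=\frac1r\int g_a\nabla u_b\cdot\nabla\bigl(\chi^2\psi'(\rho/r)\sqrt w\,P^{ab}\bigr).
\]
By \eqref{eq:rho}, $\nabla u_b\cdot\nabla\rho$ equals $g_b/\sqrt w$ up to an error of normalized size $Cr|\nabla A|_A$. So the right side is bounded by
\[
C\int_D\chi^2\bigl(|g|^2/r^2+w|\nabla A|_A^2\bigr)+C_*\int_Dw=\mathcal E .
\]
We have proved that
\begin{equation}\label{eq:key}
J(r)+c\kappa(r)\le C\beta(r)+o(1).
\end{equation}

\textbf{Step 3:} choosing the scale.

The weight $\zeta_r(\rho)$ is within a factor $2$ of $e^{-\alpha|\log(\rho/r)|}$. Since $2\eps\le\alpha$, integration gives
\[
\eps\int_0^{1/\eps}\zeta_{re^{-t}}(\rho)\,dt\le C\eps\bigl(\zeta_r(\rho)+(\rho/r)^{2\eps}\mathbf 1_{\{\rho<r\}}\bigr).
\]
So for each $r$ there is $r'\le r$ with $\beta(r')\le C\eps(\beta(r)+\kappa(r))$.

Suppose that $\liminf J>0$. By \eqref{eq:key} there is $r_1$ such that $\kappa\le C\beta$ on $(0,r_1)$ and $\beta_0:=\inf_{(0,r_1)}\beta>0$. This infimum is finite, and the previous inequality gives $\beta_0\le C\eps\beta_0$. We now fix $\eps$ with $C\eps<1$, which is a contradiction.
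\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
The function $\chi^2(1-\eta)$ is supported off $\partial X$, so \eqref{eq:boch} gives
\[
\int\chi^2(1-\eta)\bigl(|S|^2+Kf+\nabla F\cdot\nabla h\bigr)\le-\int(1-\eta)S(\nabla h,\nabla\chi^2)+J(r).
\]
Let $r\to0$ along the sequence given by Lemma \ref{lem:flux}. Young's inequality and \eqref{eq:low} show first that $\chi S\in L^2$. Passing to the limit then gives \eqref{eq:boch} for $\varphi=\chi^2$. For a general Lipschitz $\varphi\ge0$, take $\chi=\sqrt{\varphi+s^2}-s$ and let $s\to0$.

Finally, $|\nabla|\nabla h||\le|S|$ off $\partial X$. By \eqref{eq:poinc} and the interior Poincar\'e inequality, the mean oscillation of $|\nabla h|$ on any small ball $B_r(y)$ is at most $Cr\fint_{B_{Cr}(y)}|S|$. So the averages of $|\nabla h|$ with weight $(1-\dist(y,\cdot)/r)_+$ are bounded in $W^{1,2}$ near $x_0$. Letting $r\to0$ gives $|\nabla h|\in W^{1,2}$ there.
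\end{proof}

\section{Equivalence of the two intrinsic boundaries}\label{sec:intrinsic}

We prove Propositions \ref{prop:reilly}, \ref{prop:lower} and \ref{prop:all} together, by induction on $N$. If $N\ge3$ we assume all three in dimension $N-1$. This assumption is used only in the next lemma.

\subsection{Cones}

\begin{lemma}\label{lem:cone}
Let $Y=C(Z)$ be an $\ncRCD(0,N)$ cone with vertex $o$ and $\partial Y\ne\varnothing$.
\begin{enumerate}
\item If $\meas(B_1(o))\ge v$, then $\sigma(B_1(o))\ge c(N,v)$.
\item Let $h\in W^{1,2}(B_1(o))$ be continuous, with $0\le h\le1$. Suppose that $h$ vanishes on $\partial Y$ and is harmonic off $\partial Y$. Then $\sup_{B_s(o)}h\le Cs^\nu$ for $s\le\frac14$, with $\nu=1$. If $Y$ splits off $\R^{N-2}$, the same holds with $\nu=\min\bigl(\frac32,\frac1{2\Theta(o)}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=N-1$. We have $\haus^{n-1}(\partial Z)\ge c(N,v)$, trivially if $n=1$, and by Propositions \ref{prop:lower} and \ref{prop:all} for $Z$ otherwise. The coarea inequality for the radial function gives (1).

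Let $\lambda_1>0$ be the first Dirichlet eigenvalue of $Z\setminus\partial Z$. We claim that $\lambda_1\ge n$. If $n=1$, then $Z$ is an interval of length at most $\pi$ and the claim is clear. Otherwise $\G=Z$, so the first eigenfunction $\phi$ is a Dirichlet solution. Apply Proposition \ref{prop:reilly} on $Z$ with $\varphi=1$. Since $|\hess\phi|^2\ge\lambda_1^2\phi^2/n$, we get
\[
\lambda_1^2/n+(n-1-\lambda_1)\lambda_1\le0,
\]
which is the claim.

Expand $h$ in the Dirichlet eigenfunctions of $Z$. As $h$ is bounded, its $L^2$ mean on $B_s(o)$ is at most $s^{\nu_1}$, where $\nu_1>0$ solves $\nu_1(\nu_1+N-2)=\lambda_1$. Thus $\nu_1\ge1$. The function $h$ is subharmonic across $\partial Y$, so the mean value inequality turns this into a bound on the supremum. If $Y$ splits off $\R^{N-2}$, it is a Euclidean wedge of angle $2\pi\Theta(o)$, and $\nu_1=1/(2\Theta(o))$.
\end{proof}

\subsection{Removing the singular boundary points}

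\begin{proposition}\label{prop:reilly}
Let $h$ be a Dirichlet solution on $O\subseteq\G$. Then $\hess h\in L^2_\loc(O)$ and $|\nabla h|\in W^{1,2}_\loc(O)\cap L^\infty_\loc(O)$. Inequality \eqref{eq:boch} holds for $v=h$ and all $0\le\varphi\in W^{1,2}\cap L^\infty$ with compact support in $O$. If $B_1(x)\subseteq O$, $\lambda=1$ and $q$ is $1$-Lipschitz, then
\begin{equation}\label{eq:mv}
\sup_{B_{1/2}(x)}|\nabla h|^2\le C\Bigl(1+\fint_{B_1(x)}|\nabla h|^2\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Sigma=\{x\in O\cap\partial X:\Theta(x)\le\frac12-\delta\}$, with $\delta$ from Proposition \ref{prop:flat}. This set is closed in $O$. By a partition of unity, the conclusions of Proposition \ref{prop:flat} hold locally on $O\setminus\Sigma$. Fix a compact set $\Sigma_0\subseteq\Sigma$, keep the notation $f=|\nabla h|^2$ and $S=\hess h$, and put
\[
M(x,r)=r^{N-4}\Bigl(\sup_{B_{4r}(x)}h+r^{3/2}\Bigr)^2 .
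\]

\textbf{Step 1:} there are $\theta,\tau>0$ with the following property. Let $E\subseteq\Sigma_0$ consist of $(\tau,r_0)$-pinched points, let $x\in E$ and $r\le\tau r_0$, and let $\{x_j\}$ be a $\theta r$-separated subset of $E\cap B_r(x)$. Then
\[
\sum_jM(x_j,\theta r)\le\tfrac12M(x,r).
\]

Fix $\theta$, and suppose that this fails along a sequence $\tau\to0$. Rescale by $r$, and divide $h$ by $\sup_{B_{4r}(x)}h+r^{3/2}$. As $\Sigma_0\subseteq\G$, Lemma \ref{lem:conv} applies. The limit space is a cone with boundary, and the limits of $x$ and of the $x_j$ are vertices of density at most $\frac12-\delta$. So the vertices form an $\R^k$ with $k\le N-2$, and there are at most $C\theta^{-k}$ points $x_j$.

By Lemma \ref{lem:cone}(2), the ratio $\sum_jM(x_j,\theta r)/M(x,r)$ is in the limit at most $C\theta^{N-4-k+2\nu}$. If $k\le N-3$, the exponent is at least $1$. If $k=N-2$, then $\nu\ge1+2\delta$ and the exponent is at least $4\delta$. This is a contradiction once $C\theta^{4\delta}<\frac12$.

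\textbf{Step 2:} cutoff functions.

Every point of $\Sigma_0$ is $(\tau,1/l)$-pinched for some integer $l$. For each $l$, iterate Step 1 with maximal separated sets. This covers the $(\tau,1/l)$-pinched points by balls for which $\sum M$ is as small as we like. Take the union over $l$ and pass to a finite subcover. We get a cover of $\Sigma_0$ by balls $B_{r_j}(x_j)$ with $\sum_jM(x_j,r_j)$ arbitrarily small.

Now $M(x,r)\ge r^{N-1}$, and the Caccioppoli inequality gives $r^{-2}\int_{B_{2r}(x)}f\le CM(x,r)$ for small $r$. So there are Lipschitz functions $0\le\chi_k\le1$, vanishing near $\Sigma_0$, with
\[
\chi_k\to1\ \text{ a.e.},\qquad\int f|\nabla\chi_k|^2\to0 .
\]

\textbf{Step 3:} conclusion.

Let $\varphi\ge0$ be Lipschitz with compact support in $O$, and take $\Sigma_0=\Sigma\cap\supp\varphi$. Testing \eqref{eq:boch} with $\varphi^2\chi_k^2$ shows that $S\in L^2_\loc(O)$. The functions $\varphi\chi_k|\nabla h|$ are then bounded in $W^{1,2}$, so $|\nabla h|\in W^{1,2}_\loc(O)$. Testing with $\varphi\chi_k$ gives \eqref{eq:boch} for $\varphi$ in the limit, because $\int|S|\sqrt f\,|\nabla\chi_k|\to0$.

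In particular $\int(f+1)\Delta\varphi\ge-C_0\int(f+1)\varphi$ for test functions $\varphi\ge0$, where $C_0$ depends on $N$, $\lambda$ and the Lipschitz constant of $q$. Let $B_1(x)\subseteq O$ and $y\in B_{1/2}(x)$. Take $\varphi=\chi\,p_t(y,\cdot)$, where $p_t$ is the heat kernel and $\chi$ is a test cutoff for $B_{3/4}(x)$ in $B_1(x)$. By the Gaussian bounds for $p_t$ and its gradient \cite{JLZ}, the function $\Phi(t)=\int\chi(f+1)p_t(y,\cdot)$ satisfies
\[
\Phi'\ge-C_0\Phi-C\fint_{B_1(x)}(f+1)\quad\text{on }(0,1],\qquad\Phi(1)\le C\fint_{B_1(x)}(f+1).
\]
Since $\Phi(0^+)=f(y)+1$ for a.e.\ $y$, this proves \eqref{eq:mv}. After scaling, the same argument shows that $f$ is locally bounded in general. Then $S(\nabla h)\in L^2_\loc$, and \eqref{eq:boch} extends to the stated class of $\varphi$ by density.
\end{proof}

\subsection{The lower density bound}

\begin{proposition}\label{prop:lower}
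If $x\in\partial X$, $\meas(B_1(x))\ge v$, $r\le1$ and $B_r(x)\subseteq\G$, then $\sigma(B_r(x))\ge c(N,v)r^{N-1}$.
\end{proposition}

\begin{proof}
By scaling and the Bishop--Gromov inequality we may take $r=1$. Let $h\in W^{1,2}_0(B_1(x)\setminus\partial X)$ solve $\Delta h=h-d$. It is a Dirichlet solution on $B_1(x)$, with $h\le1$ and $\fint_{B_1(x)}|\nabla h|^2\le1$. By \eqref{eq:mv}, it is $C$-Lipschitz on $B_{1/4}(x)$.

Let $\varphi$ be Lipschitz and supported in $B_{1/8}(x)$. Cover $\partial X\cap\supp\varphi$ by finitely many small balls with $\sum_jr_j^{N-1}\le C\sigma(B_1(x))$. Cut $\varphi$ off on these balls, test the equation, and let the radii tend to $0$. This gives
\begin{equation}\label{eq:defect}
\Bigl|\int\nabla h\cdot\nabla\varphi+(h-d)\varphi\Bigr|\le C\sigma(B_1(x))\sup|\varphi| .
\end{equation}

Suppose that $\sigma_i(B_1(x_i))\to0$ along a sequence of such balls. Pass to a limit of the spaces, and to uniform limits $h_\infty$ and $d_\infty$ on the ball of radius $\frac18$. By \eqref{eq:defect} and \cite{AH}, $\Delta h_\infty=h_\infty-d_\infty\le h_\infty$ on the whole of this ball. As $h_\infty\ge0$ vanishes at the center, the strong maximum principle gives $h_\infty\equiv0$. Hence $d_\infty\equiv0$. This contradicts the bound on $\meas(\{d<s\})$ in Theorem \ref{thm:BNS}(1).
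\end{proof}

\begin{proposition}\label{prop:all}
$\G=X$.
\end{proposition}

\begin{proof}
Suppose that the closed set $\mathcal B=X\setminus\G\subseteq\partial X$ meets an open unit ball $B$. Put $\mu(y,r)=r^{1-N}\sigma(B_r(y))$. Choose $c_1>0$ so small that
\begin{itemize}
\item Proposition \ref{prop:lower} holds with the constant $c_1$ at the points of $B$;
\item Lemma \ref{lem:cone}(1) holds with the constant $2c_1$ for all cones obtained by blowing up at points of $B$.
\end{itemize}
Let $c_2=2^{1-N}c_1$.

\textbf{Step 1:} there is $\tau>0$ with the following property. If $y\in B$ is $(\tau,r_0)$-pinched and $\mu(y,r)\ge c_2$ for one $r\le\tau r_0$, then $\mu(y,s)\ge c_1$ for all $s\le\tau r_0$.

By iteration, it suffices to prove this for $s\in[r/2,2r]$. If that fails as $\tau\to0$, rescale by $r$ and pass to a limit cone. It has boundary, by Theorem \ref{thm:BNS}(2). At its vertex $\mu$ is independent of the radius and at least $2c_1$. Applying Theorem \ref{thm:BNS}(2) again gives a contradiction.

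\textbf{Step 2:} a point of almost maximal density.

Choose $p\in\mathcal B\cap B$ with $\Theta(p)>\sup_{\mathcal B\cap B}\Theta-\tau/2$. Choose $r_0\le1$ with $\mathcal V(p,r_0)>\Theta(p)-\tau/2$, and put $r_1=\tau r_0$. Since $\mathcal V(\cdot,r_0)$ is continuous, there is $r_2<r_1/10$ such that $B_{r_2}(p)\subseteq B$ and every point of $\mathcal B\cap B_{r_2}(p)$ is $(\tau,r_0)$-pinched.

Pick $x\in\partial X\cap B_{r_2/4}(p)$ with $\Theta(x)=\frac12$. By Theorem \ref{thm:BNS}(3), $x\in\G$. Let $p'$ be a point of $\mathcal B$ nearest to $x$, and let $s=\dist(x,p')>0$. Proposition \ref{prop:lower} applies to $B_s(x)$ and gives $\mu(p',2s)\ge c_2$. By Step 1, $\mu(p',r_1/2)\ge c_1$. Hence $\mu(p'',r_1)\ge c_2$ for every $p''\in\mathcal B\cap B_{r_2}(p)$. By Step 1 again,
\[
\mu(p'',r)\ge c_1\qquad\text{for all }p''\in\mathcal B\cap B_{r_2}(p)\text{ and }r\le r_1 .
\]

Now let $y\in\partial X\cap B_{r_2/4}(p)$ and $r\le r_2$. If $B_{r/2}(y)\subseteq\G$, then $\mu(y,r)\ge c_2$ by Proposition \ref{prop:lower}. Otherwise $B_r(y)$ contains $B_{r/2}(p'')$ for some $p''$ as above, and again $\mu(y,r)\ge c_2$. So $p\in\G$, a contradiction.
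\end{proof}

This closes the induction.

\subsection{Proof of Theorem \ref{thm:main}}

Item (2) is Propositions \ref{prop:lower} and \ref{prop:all} combined. By (2) and Lemma \ref{lem:conv}, the vertex of any tangent cone $C(Z)$ at a point of $\partial X$ is a boundary point. So $\partial Z\ne\varnothing$, hence $\mathcal FZ\ne\varnothing$. This proves (3).

For (4), the set of $t\in(0,1)$ with $\gamma(t)\in\partial X$ is closed, and we show that it is open. Suppose that $\gamma(t)\in\partial X$, $t_i\to t$ and $\gamma(t_i)\notin\partial X$. Choose $0<r_i<d(\gamma(t_i))$, so that $r_i\to0$. Rescale by $r_i$, and pass to limits $(Y,y)$ based at $\gamma(t)$ and $(Y',y')$ based at $\gamma(t_i)$. By Theorem \ref{thm:Deng}, their pointed unit balls are isometric. But $y\in\partial Y$ by (2), while $B_1(y')$ misses $\partial Y'$ by Theorem \ref{thm:BNS}(2). This is a contradiction. Since $\partial X$ is closed, a geodesic with an endpoint outside $\partial X$ falls under the second alternative, which gives strong convexity.

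For (1), let $\varphi_0\ge0$ be Lipschitz with compact support in $X\setminus\partial X$. Fix $o\in X$ and put $q=\min\bigl(d,(R-\dist(o,\cdot))_+\bigr)$, with $R$ so large that $q=d$ near $\supp\varphi_0$. For $\lambda>|K|$, let $h\in W^{1,2}_0(X\setminus\partial X)$ solve $\Delta h=\lambda h-q$. It is a Dirichlet solution on $X=\G$.

Put $\ell=1/(\lambda+K)$ and $\phi=(1-\ell/|\nabla h|)_+$. Apply Proposition \ref{prop:reilly} with $\varphi=\chi^2\phi$, where $\chi$ is a cutoff function. We have
\[
\hess h(\nabla h,\nabla\phi)\ge0,\qquad\nabla F\cdot\nabla h\ge\lambda|\nabla h|^2-|\nabla h| .
\]
Absorbing the Hessian term, we obtain
\[
(\lambda+K)\int\chi^2(|\nabla h|-\ell)_+^2\le\int|\nabla h|^2|\nabla\chi|^2 .
\]
Letting $\chi\to1$ gives $|\nabla h|\le\ell$. By the Sobolev-to-Lipschitz property, $h\le\ell d$. Therefore
\[
-\int\nabla\varphi_0\cdot\nabla(\lambda h)=\int\varphi_0\,\lambda(\lambda h-d)\le-\frac{\lambda K}{\lambda+K}\int\varphi_0\,d .
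\]
As $\lambda\to\infty$ we have $\lambda h\to q$ in $W^{1,2}$, because $q\in W^{1,2}_0(X\setminus\partial X)$. This proves (1).\qed

\section{The boundary of a subspace}\label{sec:extrinsic}

We first give an $\ncRCD$ counterpart of the invariance of domain theorem \cite[Theorem 3.1]{KZ}. The proof is a dimension count, similar in spirit to the one used for openness in \cite{LPQ}.

\begin{proposition}\label{prop:inv}
Let $X,Y$ be $\ncRCD$ spaces of dimension $N$, let $O\subseteq Y\setminus\partial Y$ be open, and let $\Phi:O\to X$ be continuous and injective. Then $\Phi(O)$ is open and disjoint from $\partial X$.
\end{proposition}

\begin{proof}
Let $B\Subset O$ be an open ball centered at $y$. Let $D$ be an open ball centered at $\Phi(y)$ that misses $\Phi(\bar B\setminus B)$. The restriction $\Phi|_{\bar B}$ is an embedding, and topological dimension is at most Hausdorff dimension. So the closed set $E=C_X\cup\Phi(C_Y\cap\bar B)$ has topological dimension at most $N-2$ \cite{HW}.

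The manifold with boundary $D\setminus C_X$ is connected. Indeed, by Theorem \ref{thm:Deng}, points arbitrarily near any two of its points can be joined to a common point near $\Phi(y)$ by geodesics of regular points, and these geodesics stay in $D$. A closed set of dimension at most $N-2$ does not separate a connected $N$-manifold \cite{HW}. So $D\setminus E$ is connected, and it is dense in $D$.

The set $\Phi(\bar B)\cap(D\setminus E)$ is closed in $D\setminus E$, and it is nonempty for reasons of dimension. By Brouwer's theorem it is open and misses $\partial X$. Hence it equals $D\setminus E$, and $D\subseteq\Phi(\bar B)$. It also follows that $D\cap\partial X\subseteq E$. If $D\cap\partial X$ were nonempty it would contain an $(N-1)$-manifold, so it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
The inclusion $\bar\Omega\to X$ is $1$-Lipschitz and injective. By Proposition \ref{prop:inv}, $\bar\Omega\setminus\partial\bar\Omega$ is open in $X$ and misses $\partial X$. So it lies in ${\rm Int}_{\rm top}(\bar\Omega)\setminus\partial X=\Omega\setminus\partial X$. Conversely, $\dist_\Omega$ and $\dist$ agree near each point of $\Omega$, so $\Omega\setminus\partial X$ misses $\partial\bar\Omega$. Thus
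\[
\bar\Omega\setminus\partial\bar\Omega=\Omega\setminus\partial X .
\]
Together with Theorem \ref{thm:main}(3) for $\bar\Omega$, this is (1).

By Theorem \ref{thm:main}(4), the set $\Omega\setminus\partial X$ is strongly convex in $\bar\Omega$. The two metrics agree locally on it, so (2) follows.

For (3), let $\gamma:[0,1]\to\bar\Omega$ be a geodesic and $0<s<\frac12$. Since geodesics do not branch, $\gamma|_{[s,1-s]}$ is the only geodesic between its endpoints. Approximate these endpoints by points of $\Omega\setminus\partial X$. The geodesics joining the approximating points converge to $\gamma|_{[s,1-s]}$, and they are local geodesics of $X$ by (2). Now let $s\to0$.
\end{proof}

\section{Applications}\label{sec:app}

The first application is the stability of boundary points, which was left open in \cite{BNS}.

\begin{corollary}
If $\ncRCD(K,N)$ spaces $X_i$ converge to $X$ in the pGH sense without collapsing, then $\partial X_i\to\partial X$ in the Kuratowski sense.
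\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main}(2) with Lemma \ref{lem:conv}.
\end{proof}

Next, a curvature bound on a subspace forces its topological boundary to be mean convex in a weak sense.

\begin{corollary}
In Theorem \ref{thm:sub}, assume that $\bar\Omega\cap\partial X=\varnothing$ and $\Omega\neq X$. Then $\Omega$ is locally totally geodesic in the sense of \cite{KZ}, and $b=\dist(\cdot,X\setminus\Omega)$ satisfies $\Delta b\le-K'b$ in $\Omega$.
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{thm:sub}(2). A shortest path from a point of $\Omega$ to $X\setminus\Omega$ lies in $\Omega$ except for its endpoint. So $b=\dist_\Omega(\cdot,\partial\bar\Omega)$ by Theorem \ref{thm:sub}(1), and Theorem \ref{thm:main}(1) applies to $\bar\Omega$.
\end{proof}

\begin{remark}
By \cite[Theorems 4.3, 4.5 and 4.6]{PPV}, the lower density bound in Theorem \ref{thm:main}(2) is equivalent to the statement that the double of $X$ along $\partial X$ is semilocally doubling and supports a semilocal $1$-Poincar\'e inequality. That statement therefore holds for every $\ncRCD$ space with boundary. We do not prove here that the double is an RCD space, nor the conjecture of \cite{KZ} on subspaces with an arbitrary reference measure.
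\end{remark}

\end{document}
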